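\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,times,fullpage,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\newtheorem*{walksat}{WalkSAT}
\newtheorem*{lLLL}{Lopsided LLL}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zn}{\mathbb{Z}_N}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title{Single-Variable Local Search and the Lov\'{a}sz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Moser--Tardos algorithm makes the Lov\'{a}sz Local Lemma constructive by resampling all variables of a violated constraint. Local search algorithms such as WalkSAT change only one. We prove that one is enough. Resampling a single random variable of a violated constraint finds a solution quickly under the Lopsided Local Lemma condition, and up to Shearer's bound, from every initial assignment and however the constraint is chosen. In particular, WalkSAT solves in polynomial expected time every $k$-CNF formula in which each clause conflicts with at most $2^k/\ee-1$ others, or each variable occurs at most $(2/\ee-o(1))2^k/k$ times. Both bounds are asymptotically the largest that guarantee satisfiability. We also give a general convergence criterion for focused algorithms that change one variable per step. The proof obtains a potential function by tropicalizing a vector supplied by a version of the quantum Local Lemma.
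\end{abstract}

\newpage
\section{Introduction}\label{sec:intro}

Let $\Omega=\prod_{v\in V}\Omega_v$ be the set of assignments to $n$ variables with finite domains, and let $f_1,\ldots,f_m$ be subsets of $\Omega$ that we wish to avoid. In the language of Achlioptas and Iliopoulos~\cite{AI,AIfocused}, each $f_i$ is a \emph{flaw}, it is \emph{present} in the states it contains, and a state with no flaw present is \emph{flawless}. Each flaw has a non-empty \emph{scope} $V_i\subseteq V$ and a non-empty set $A_i\subseteq\prod_{v\in V_i}\Omega_v$ of forbidden \emph{patterns}, so that $f_i=\{\sigma:\sigma_{V_i}\in A_i\}$. For example, a clause of a CNF formula is a flaw with one pattern. Two distinct flaws \emph{conflict} if a pattern of one and a pattern of the other give different values to some variable. We write $\Gamma(i)$ for the set of $j$ such that $f_j$ conflicts with $f_i$, and $\Gamma^+(i)=\Gamma(i)\cup\{i\}$.

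A local search algorithm is \emph{focused} if every step selects a present flaw and acts on its variables. The standard example is the random walk of Papadimitriou~\cite{Papa}. It underlies Sch\"oning's algorithm~\cite{Schoening} and, with greedy moves added, a family of practical satisfiability solvers~\cite{SKC}.

\begin{walksat}
While some clause is violated, select a violated clause and flip one of its variables, chosen uniformly at random.
\end{walksat}

Worst-case guarantees for focused search come largely from the Lov\'{a}sz Local Lemma (LLL)~\cite{EL}. In our setting its lopsided form~\cite{ES} reads as follows.

\begin{lLLL}
Let $\mu=\prod_v\mu_v$ be a product measure on $\Omega$. A flawless state exists if there are positive numbers $\psi_1,\ldots,\psi_m$ such that for every $i\in[m]$,
\begin{equation}\label{eq:LLL}
\zeta_i:=\frac{\mu(f_i)}{\psi_i}\prod_{j\in\Gamma^+(i)}(1+\psi_j)\le 1 \enspace .
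\end{equation}
\end{lLLL}

For $k$-CNF formulas, \eqref{eq:LLL} holds if every clause conflicts with at most $2^k/\ee-1$ others. Shearer~\cite{Shearer} found the best criterion that depends only on the probabilities of the events and the graph of their dependencies. Moser and Tardos~\cite{MT} proved that under~\eqref{eq:LLL} a flawless state is found quickly by repeatedly resampling \emph{all} variables of a present flaw, and Kolipaka and Szegedy~\cite{KS} extended their analysis to Shearer's criterion. Harvey and Vondr\'{a}k~\cite{HV} and Kolmogorov~\cite{Kolm} treated general probability spaces, using steps that restore the measure $\mu$ after conditioning on a flaw.

Achlioptas and Iliopoulos~\cite{AIfocused} proposed a theory of focused search in which steps need not restore any measure. Each flaw receives a \emph{charge}, computed from the transition probabilities of the algorithm, and the charges replace the probabilities in~\eqref{eq:LLL}. The theory was developed further in~\cite{AIK,AIS}. It says little about WalkSAT, however. The charge of a clause under the uniform measure is $1/k$ instead of $2^{-k}$, so a clause may conflict with only $O(k)$ others. We know of no published analysis of WalkSAT on arbitrary formulas that allows this number to be exponential in $k$.

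In this work we show that changing one variable at a time loses nothing in the convergence criterion.
\begin{itemize}
\item
Resampling one uniformly random variable of a present flaw converges under~\eqref{eq:LLL} and under Shearer's criterion, for every initial state and every flaw choice. \hfill(Theorems~\ref{thm:simple} and~\ref{thm:main})
\item
Every focused algorithm that changes one variable per step has a charge, given by an entropy, and it converges if its charges satisfy Shearer's criterion. \hfill(Theorem~\ref{thm:main})
\item
WalkSAT solves $k$-CNF formulas of bounded degree asymptotically up to the point where they can be unsatisfiable, including the leading constant. \hfill(Theorem~\ref{thm:walksat})
\item
If only a fraction $\eta>1/2$ of the flips are WalkSAT steps and the rest are arbitrary, the admissible degree is $2^{(2-1/\eta)k}$ up to lower order terms in the exponent. \hfill(Theorem~\ref{thm:noise})
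\end{itemize}

\subsection{Beyond Counting Random Bits}

The analyses cited above credit a step for the randomness it consumes. So does the partial resampling framework of Harris and Srinivasan~\cite{HS}. A Moser--Tardos step consumes $k$ bits, which pay for naming one of about $2^k$ neighboring clauses. A WalkSAT step consumes $\log_2 k$ bits.

Changing the measure does not remove this obstacle. The charge of a clause in~\cite{AIfocused} is at least $\mu(\sigma)/(k\mu(\tau))$ for each of its transitions $\sigma\to\tau$. If two clauses disagree in exactly one variable, then some transition of the first is the reverse of a transition of the second. Hence their charges have product at least $1/k^2$ for every $\mu$.

Our charge credits a step for the randomness of its \emph{parallel version}, in which all variables of the flaw move independently, at rates proportional to those of the actual step. The parallel version of a WalkSAT step is a Moser--Tardos step.

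\subsection{Potentials via Linear Algebra}

We construct a function $\Phi:\Omega\to\R$ of small range that increases in expectation at every step. Papadimitriou's analysis of 2-SAT tracks a linear function, the agreement with a fixed solution. Linear functions cannot serve in general: if two clauses on the same variables have complementary patterns, the drifts of a linear function at these clauses sum to zero. We use a maximum of many linear functions,
\[
\Phi(\sigma)=\max_b\Bigl\{w(b)+\sum_{v\in V}r^b_v(\sigma_v)\Bigr\}\enspace ,
\]
with random coefficients $r^b_v$. Suppose that in each state containing $f_i$ the maximum is attained by many $b$, whose coefficients on $V_i$ differ. Then $\Phi$ has a corner at that state, and changing a random variable of $V_i$ tends to increase it. The difficulty is to choose offsets $w(b)$ that create these ties at all flaws simultaneously.

We take $w(b)$ to be the degree of the $b$-th entry of a vector $P$ of polynomials. A linear relation among polynomials forces a tie among their degrees, and several independent relations force a large tie. It therefore suffices to find a nonzero $P$ that satisfies a system of local linear equations, one group for each flaw. This is a question about dimensions, and it is answered by a Local Lemma for subspaces.

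Several ingredients have earlier sources. The Local Lemma for subspaces is the quantum LLL of Ambainis, Kempe and Sattath~\cite{AKS}, extended to Shearer's criterion by Sattath, Morampudi, Laumann and Moessner~\cite{SMLM}. We prove the variant that we need. Passing from linear relations to ties is basic in tropical geometry~\cite{MS}, and our bound on the size of a tie is the BCH bound of coding theory. Bounding drift by the measure of a set of supporting linear functions is the idea of the Alexandrov--Bakelman--Pucci estimate and its discrete versions~\cite{KT}. Our choice of coefficients is the Gumbel perturbation used in Perturb-and-MAP methods~\cite{PY,HJ}.

\section{Statement of Results}\label{sec:results}

\begin{definition}\label{def:shearer}
A set $I\subseteq[m]$ is \emph{independent} if no two of its flaws conflict. For $x\in(0,\infty)^m$ and $S\subseteq[m]$, let
\[
Z_S(x)=\sum_{\text{independent } I\subseteq S}\ \prod_{i\in I}(-x_i)\enspace ,
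\]
and let $Z(x)=Z_{[m]}(x)$. We say that $x$ \emph{satisfies Shearer's condition} if $Z_S(x)>0$ for all $S\subseteq[m]$.
\end{definition}

Splitting the sum according to whether $i\in I$ gives, for every $i\in S$,
\begin{equation}\label{eq:rec}
Z_S=Z_{S\setminus\{i\}}-x_i\,Z_{S\setminus\Gamma^+(i)}\enspace .
\end{equation}
Our proofs use only that flaws which are not adjacent do not conflict. All results therefore remain true for any larger graph, such as the usual one that joins flaws with intersecting scopes.

\subsection{Setup}\label{sec:setup}

Let $k=\max_i|V_i|$, and let $\sigma^{v\to y}$ denote the state $\sigma$ with the value of $v$ replaced by $y$. A \emph{single-variable walk} starts at a state $\sigma_1$ and stops when it reaches a flawless state. At a flawed state $\sigma$ it does the following.
\begin{enumerate}
\item
It selects a present flaw $f_i$ and a distribution $\rho$ on the pairs $(v,y)$ with $v\in V_i$ and $y\in\Omega_v$.
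\item
It draws $(v,y)$ from $\rho$, using fresh randomness, and moves to $\sigma^{v\to y}$.
\end{enumerate}
We say that the step \emph{addresses} $f_i$. The selection of $f_i$ and $\rho$ may depend on the entire history, and may be randomized or adversarial. Every focused algorithm that changes at most one variable per step has this form.

As in~\cite{AIfocused}, we fix a measure $\mu$ that belongs to the analysis and need not be known to the algorithm. Here $\mu=\prod_v\mu_v$ is any product measure with full support.

\subsection{Definition of Flaw Charges}

Consider a step that addresses $f_i$ at $\sigma$ with distribution $\rho$. Call a number $\lambda\in(0,|V_i|]$ \emph{admissible} if $\lambda\sum_{y\neq\sigma_v}\rho(v,y)\le1$ for every $v\in V_i$. For such $\lambda$, let $\kappa_v^\lambda$ be the distribution on $\Omega_v$ that gives probability $\lambda\rho(v,y)$ to each $y\neq\sigma_v$ and the remaining probability to $\sigma_v$. Resampling every $v\in V_i$ independently from $\kappa^\lambda_v$ is the parallel version of the step at rate $\lambda$. The \emph{charge} of the step is
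\begin{equation}\label{eq:charge}
\mu(f_i)\cdot\inf_{\text{admissible }\lambda}\ \exp\Bigl(\sum_{v\in V_i}\KL(\kappa_v^\lambda\,\|\,\mu_v)\Bigr)\enspace ,
\end{equation}
where $\KL(\kappa\|\mu_v)=\sum_y\kappa(y)\ln(\kappa(y)/\mu_v(y))$. The charge $\gamma_i$ of the flaw is the supremum of~\eqref{eq:charge} over all steps with which the walk may address $f_i$. If there are no such steps we set $\gamma_i=\mu(f_i)$. Section~\ref{sec:charging} computes charges for several algorithms.

\subsection{A Simple Walk}

The \emph{simple walk} addresses $f_i$ by choosing $v\in V_i$ uniformly and resampling it from $\mu_v$.

\begin{theorem}\label{thm:simple}
Suppose that there are positive numbers $\psi_i$ for which~\eqref{eq:LLL} holds with $\delta=1-\max_i\zeta_i>0$. Then for every initial state $\sigma_1$ and every flaw choice, the simple walk reaches a flawless state after at most $kT_0/\delta$ steps in expectation, where
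\[
T_0=2\ln\frac{1}{\mu(\sigma_1)}+2\sum_{i=1}^m\ln(1+\psi_i)\enspace .
\]
\end{theorem}

Up to the factor $k$ and a constant, this has the form of the bounds in~\cite{AIfocused} for a fixed initial state. Those bounds concern particular rules for flaw choice, while here the rule is arbitrary.

\subsection{A General Theorem}

All our upper bounds come from one lemma, which does not mention any algorithm. For $\Phi:\Omega\to\R$ write
\[
\Delta_{v,y}\Phi(\sigma)=\Phi(\sigma^{v\to y})-\Phi(\sigma)\enspace .
\]
A \emph{perturbation} is a tuple $r=(r_v)_{v\in V}$ of functions $r_v:\Omega_v\to\R$. For a state or pattern $a$, we let $r(a)$ be the sum of $r_v(a_v)$ over the variables that $a$ assigns.

\begin{lemma}\label{lem:potential}
Let $x$ satisfy Shearer's condition, and write $x_i=\sum_{a\in A_i}x_{i,a}$ with all $x_{i,a}>0$. Let $\nu=\prod_v\nu_v$, where $\nu_v$ is a Borel probability measure on $\R^{\Omega_v}$, and let $B$ be a bounded Borel set of perturbations with $\nu(B)>1-Z(x)$. Then there is a function $\Phi:\Omega\to\R$ with the following properties.
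\begin{enumerate}
\item[(a)]
For all $\sigma,\tau\in\Omega$, we have $\Phi(\tau)-\Phi(\sigma)\le\sup_{r\in B}\,\{r(\tau)-r(\sigma)\}$.
\item[(b)]
For every $i\in[m]$ and every $\sigma\in f_i$, with pattern $a=\sigma_{V_i}$,
\[
\prod_{v\in V_i}\nu_v\bigl\{r_v:\ r_v(y)-r_v(\sigma_v)\le\Delta_{v,y}\Phi(\sigma)\text{ for all }y\in\Omega_v\bigr\}\ \ge\ x_{i,a}\enspace .
\]
\end{enumerate}
\end{lemma}

Part (a) bounds the range of $\Phi$. Part (b) bounds its increments from below, since each factor is nondecreasing in them. A suitable $\nu$ turns (b) into a drift inequality for all single-variable walks at once.

\begin{theorem}[Main result]\label{thm:main}
Consider a single-variable walk with charges $\gamma_i$, and let $M_i$ be the number of its steps that address $f_i$. If $x$ satisfies Shearer's condition and $x_i>\gamma_i$ for all $i$, then
\[
\sum_{i=1}^m\frac{\E[M_i]}{|V_i|}\,\ln\frac{x_i}{\gamma_i}\ \le\ T_0:=2\ln\frac{1}{\mu(\sigma_1)}+2\ln\frac{1}{Z(x)}\enspace .
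\]
In particular, the expected number of steps is at most $kT_0/\min_i\ln(x_i/\gamma_i)$.
\end{theorem}

\begin{remark}
Suppose that $x'=(1+\epsilon)^2\gamma$ satisfies Shearer's condition for some $\epsilon\in(0,1]$, and let $x=(1+\epsilon)\gamma$. Then $Z_S(x)=\E[Z_{S\cap R}(x')]$, where $R$ contains each index independently with probability $1/(1+\epsilon)$. So $x$ satisfies the condition too, and the term $R=\emptyset$ gives $Z(x)\ge(\epsilon/(1+\epsilon))^m$. The expected number of steps is thus $O\bigl(\frac{k}{\epsilon}(\ln\frac{1}{\mu(\sigma_1)}+m\ln\frac{2}{\epsilon})\bigr)$. Since the condition is open, such an $\epsilon$ exists whenever $\gamma$ satisfies it.
\end{remark}

\subsubsection{Proof of Theorem~\ref{thm:simple} from Theorem~\ref{thm:main}}

We use the following standard fact, whose proof we include.

\begin{lemma}\label{lem:psi}
If $x_i\prod_{j\in\Gamma^+(i)}(1+\psi_j)\le\psi_i$ for all $i$, then $x$ satisfies Shearer's condition and $Z(x)\ge\prod_i(1+\psi_i)^{-1}$.
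\end{lemma}
\begin{proof}
We show by induction on $|S|$ that $Z_S\ge Z_{S\setminus\{i\}}/(1+\psi_i)>0$ for all $i\in S$. Removing the neighbors of $i$ one at a time, the induction hypothesis gives $Z_{S\setminus\Gamma^+(i)}\le Z_{S\setminus\{i\}}\prod_{j\in\Gamma(i)}(1+\psi_j)$. By~\eqref{eq:rec}, $Z_S\ge Z_{S\setminus\{i\}}\bigl(1-\psi_i/(1+\psi_i)\bigr)$, as required.
\end{proof}

For the simple walk, $\lambda=|V_i|$ is admissible and gives $\kappa_v^\lambda=\mu_v$, so $\gamma_i=\mu(f_i)$. Lemma~\ref{lem:psi} applies to $x_i=\mu(f_i)/\zeta_i$, and $\ln(x_i/\gamma_i)=\ln(1/\zeta_i)\ge\delta$. Theorem~\ref{thm:main} now gives Theorem~\ref{thm:simple}.

\subsection{Sharpness and Scope}

For the simple walk, Theorem~\ref{thm:main} reaches the criterion that Shearer proved optimal for the abstract LLL. For $k$-CNF formulas our bounds cannot be improved asymptotically by any algorithm, because slightly beyond them there may be no solution.

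The results have limits. They concern product spaces and steps that change one variable, so they complement those of~\cite{MT,HV,AIfocused} and do not contain them. The running times are in general larger than that of the Moser--Tardos algorithm from a random start. Finally, we have no efficient way to evaluate $\Phi$. It is used only in the analysis.

\subsection{Applications: WalkSAT with and without Greedy Moves}

In Section~\ref{sec:sat} we apply Lemma~\ref{lem:potential} to CNF formulas, with bounded perturbations. The resulting potential changes by at most $1$ under any flip. This gives explicit running times and exponential tail bounds for WalkSAT, and it lets the analysis absorb flips chosen by any heuristic.

\section{Charging Flaws}\label{sec:charging}

Relative entropy is non-negative, so $\gamma_i\ge\mu(f_i)$ always, and the simple walk attains equality. The next proposition covers rules that use the state or the history to bias their choices. We write $H$ for the binary entropy function, in bits.

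\begin{proposition}\label{prop:charges}
Let $\mu$ be uniform.
\begin{enumerate}
\item[(i)]
A step that addresses a clause by flipping each $v\in V_i$ with probability $\rho_v$, where $\sum_v\rho_v=1$, has charge at most $2^{-\sum_vH(\lambda\rho_v)}$ for every admissible $\lambda$.
\item[(ii)]
If the flipped variable is uniform in some set of $s$ variables of the clause, the charge is at most $2^{-s}$.
\item[(iii)]
If $\max_v\rho_v\le K\min_v\rho_v$, the charge is at most $2^{-|V_i|H(1/(K+1))}$.
\item[(iv)]
Let $f_i$ be any flaw. If a step chooses $v\in V_i$ uniformly, and then a uniform value from a set $L_v\subseteq\Omega_v$ with $|L_v|\ge Q$, its charge is at most $|A_i|\,Q^{-|V_i|}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (i) we have $\mu(f_i)=2^{-|V_i|}$ and $\KL(\kappa^\lambda_v\|\mu_v)=(1-H(\lambda\rho_v))\ln2$. For (ii) take $\lambda=s/2$. For (iii) take $\lambda=1/((K+1)\min_v\rho_v)$. Then every $\lambda\rho_v$ lies in $[\frac{1}{K+1},\frac{K}{K+1}]$, and $\lambda=\sum_v\lambda\rho_v\le|V_i|$. For (iv) take $\lambda=|V_i|$, so that $\kappa_v^\lambda$ is uniform on $L_v$ and $\KL(\kappa_v^\lambda\|\mu_v)\le\ln(|\Omega_v|/Q)$.
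\end{proof}

For example, suppose that each clause conflicts with at most $D\ge1$ others. An algorithm may rank the variables of a violated clause by any heuristic and flip a random one of the best $s$. By (ii), Lemma~\ref{lem:psi} with $\psi_i=1/D$, and Theorem~\ref{thm:main}, it converges as soon as $2^s\ge\ee(D+1)$.

\section{Proof of Lemma~\ref{lem:potential}}\label{sec:potential}

Section~\ref{sec:operators} proves a Local Lemma for linear operators. Section~\ref{sec:sample} replaces $\nu$ by a finite sample. Section~\ref{sec:shifts} builds operators from the sample and obtains a vector $P$, and Section~\ref{sec:leading} reads off the potential from the degrees of its entries. Throughout, $Z=Z(x)$. Note that $x_{i,a}\le x_i<1$, because $Z_{\{i\}}>0$.

\subsection{A Local Lemma for Operators}\label{sec:operators}

Let $N$ be a positive integer, let $\omega\in\mathbb{C}$ be a primitive $N$-th root of unity, and let $\mathcal{H}$ be a nonzero finite-dimensional vector space over a field containing $\mathbb{C}$. If $U$ is an operator on $\mathcal{H}$ with $U^N=I$, then the operators
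\[
\Pi_\ell(U)=\frac1N\sum_{h\in\Zn}\omega^{-\ell h}\,U^h\qquad(\ell\in\Zn)
\]
are the projections onto the eigenspaces of $U$. Every $U$-invariant subspace is the direct sum of its images under these projections.

\begin{lemma}\label{lem:operators}
For $i\in[m]$ and $a\in A_i$, let $U_{i,a}$ be an operator on $\mathcal{H}$ with $U_{i,a}^N=I$. Assume that $U_{i,a}$ and $U_{j,a'}$ commute whenever $j\notin\Gamma^+(i)$. Then there are sets $J_{i,a}\subset\Zn$, each consisting of $\lfloor x_{i,a}N\rfloor$ consecutive residues, such that the subspace
\[
X=\bigl\{P\in\mathcal{H}:\ \Pi_\ell(U_{i,a})P=0\text{ for all }i\in[m],\ a\in A_i,\ \ell\in J_{i,a}\bigr\}
\]
has dimension at least $Z\dim\mathcal{H}$.
\end{lemma}
\begin{proof}
Choose the first residue of each $J_{i,a}$ uniformly and independently. For $S\subseteq[m]$, let $X_S$ be the subspace defined by the conditions with $i\in S$, and let $d_S=\E[\dim X_S]/\dim\mathcal{H}$.

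Fix $i\in S$ and put $S'=S\setminus\Gamma^+(i)$. Condition on the sets $J_{j,a'}$ with $j\in S'$, and fix $a\in A_i$. The projections that define $X_{S'}$ commute with $U_{i,a}$. So $X_{S'}$ is $U_{i,a}$-invariant, and it is the direct sum of the spaces $\Pi_\ell(U_{i,a})X_{S'}$. Inside $X_{S'}$, the conditions for $(i,a)$ therefore define a subspace of codimension
\[
\sum_{\ell\in J_{i,a}}\dim\bigl(\Pi_\ell(U_{i,a})X_{S'}\bigr)\enspace .
\]
Each residue lies in $J_{i,a}$ with probability at most $x_{i,a}$, so this codimension has conditional expectation at most $x_{i,a}\dim X_{S'}$. Summing over $a$, the expected codimension of $X_{\{i\}}\cap X_{S'}$ in $X_{S'}$ is at most $x_i\,\E[\dim X_{S'}]$.

Since $X_{S\setminus\{i\}}\subseteq X_{S'}$, the codimension of $X_S=X_{\{i\}}\cap X_{S\setminus\{i\}}$ in $X_{S\setminus\{i\}}$ is at most that of $X_{\{i\}}\cap X_{S'}$ in $X_{S'}$. Hence
\begin{equation}\label{eq:dimrec}
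d_S\ge d_{S\setminus\{i\}}-x_i\,d_{S'}\enspace .
\end{equation}

We now show by induction on $|S|$ that $d_S/Z_S\ge d_{S\setminus\{i\}}/Z_{S\setminus\{i\}}$ for all $i\in S$. Let $c$ denote the right-hand side. Since $S'\subseteq S\setminus\{i\}$, repeated use of the induction hypothesis gives $d_{S'}\le cZ_{S'}$. By~\eqref{eq:dimrec} and~\eqref{eq:rec},
\[
d_S\ge c\,\bigl(Z_{S\setminus\{i\}}-x_iZ_{S'}\bigr)=c\,Z_S\enspace .
\]
As $d_\emptyset=Z_\emptyset=1$, we get $d_{[m]}\ge Z$. Some choice of the sets $J_{i,a}$ attains at least the expectation.
\end{proof}

\subsection{Sampling the Perturbations}\label{sec:sample}

For every $v\in V$ and $h\in\Zn$, draw $r_v^{(h)}$ from $\nu_v$, all independently. For $b\in\Zn^V$, let $r^b$ be the perturbation with $r^b_v=r_v^{(b_v)}$. Each $r^b$ has law $\nu$. Let $\one_i\in\Zn^V$ be the indicator vector of $V_i$.

For $a\in A_i$ and a real vector $u=(u_{v,y})_{v\in V_i,\,y\in\Omega_v}$, let
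\[
C_{i,a}(u)=\bigl\{r:\ r_v(y)-r_v(a_v)\le u_{v,y}\text{ for all }v\in V_i,\ y\in\Omega_v\bigr\}\enspace ,
\]
and let $F_{i,a}(u)=\nu(C_{i,a}(u))$. Thus $F_{i,a}$ is the distribution function of the random vector $(r_v(y)-r_v(a_v))_{v,y}$. Since $\nu$ is a product measure, the left-hand side of Lemma~\ref{lem:potential}(b) equals $F_{i,a}(u)$ for $u_{v,y}=\Delta_{v,y}\Phi(\sigma)$.

\begin{lemma}\label{lem:sample}
For every large enough $N$ there is an outcome of the sample with the following properties.
\begin{enumerate}
\item[(S1)]
Fewer than $ZN^n$ indices $b\in\Zn^V$ have $r^b\notin B$.
\item[(S2)]
For all $i\in[m]$, $a\in A_i$, $b\in\Zn^V$ and all $u$,
\[
\frac1N\,\bigl|\{h\in\Zn:\ r^{b+h\one_i}\in C_{i,a}(u)\}\bigr|\le F_{i,a}(u)+N^{-1/3}\enspace .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Markov's inequality, (S1) fails with probability at most $(1-\nu(B))/Z$. This is a constant smaller than~$1$.

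Fix $i$, $a$ and $b$. As $h$ ranges over $\Zn$, the restrictions of $r^{b+h\one_i}$ to $V_i$ use disjoint sets of draws, so they are $N$ independent samples from $\prod_{v\in V_i}\nu_v$. The left-hand side of (S2) is therefore an empirical version of the distribution function $F_{i,a}$, in dimension $q=\sum_{v\in V_i}|\Omega_v|$. The Vapnik--Chervonenkis inequality for orthants~\cite[Theorem 12.5]{DGL} states that the empirical distribution function of $N$ independent samples in $\R^q$ differs from the true one by more than $\epsilon$ at some point with probability at most $8(N+1)^q\ee^{-N\epsilon^2/32}$. Take $\epsilon=N^{-1/3}$ and a union bound over the $N^n\sum_i|A_i|$ triples $(i,a,b)$. The probability that (S2) fails tends to $0$ as $N\to\infty$.
\end{proof}

We fix a large $N$ and such an outcome.

\subsection{Twisted Shifts}\label{sec:shifts}

Let $\mathcal{R}$ be the ring of finite formal sums $\sum_\alpha c_\alpha z^\alpha$, with complex coefficients and real exponents. The \emph{degree} of a nonzero element is its largest exponent with a nonzero coefficient, and $\deg0=-\infty$. Degrees add under multiplication, so $\mathcal{R}$ is an integral domain. Let $\mathbb{K}$ be its field of fractions, and let $\mathcal{H}$ be the space of functions $P:\Zn^V\to\mathbb{K}$. It has dimension $N^n$.

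For $v\in V$ and $y\in\Omega_v$, define an operator $U_{v,y}$ on $\mathcal{H}$ by
\[
(U_{v,y}P)(b)=z^{\,r_v^{(b_v+1)}(y)-r_v^{(b_v)}(y)}\;P(b+e_v)\enspace ,
\]
where $e_v$ is the $v$-th unit vector. This operator shifts only the coordinate $b_v$, and its multiplier depends only on $b_v$. So operators belonging to different variables commute. For $a\in A_i$ let
\[
U_{i,a}=\prod_{v\in V_i}U_{v,a_v}\enspace .
\]
The multipliers telescope, giving
\begin{equation}\label{eq:power}
(U_{i,a}^hP)(b)=z^{\,r^{b+h\one_i}(a)-r^b(a)}\;P(b+h\one_i)\enspace .
\end{equation}
In particular $U_{i,a}^N=I$. If $j\notin\Gamma^+(i)$, then any $a\in A_i$ and $a'\in A_j$ agree on their common variables. Each factor of $U_{i,a}$ then either equals a given factor of $U_{j,a'}$ or belongs to a different variable, so $U_{i,a}$ and $U_{j,a'}$ commute.

Lemma~\ref{lem:operators} now gives sets $J_{i,a}$ and a subspace $X$ of dimension at least $ZN^n$. By (S1), requiring $P(b)=0$ whenever $r^b\notin B$ imposes fewer than $ZN^n$ linear conditions. Hence there is a nonzero $P\in X$ such that
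\begin{equation}\label{eq:support}
P(b)\neq0\quad\Longrightarrow\quad r^b\in B\enspace .
\end{equation}
After clearing denominators, all entries of $P$ lie in $\mathcal{R}$. By~\eqref{eq:power}, the fact that $P\in X$ says that for all $i\in[m]$, $a\in A_i$ and $b\in\Zn^V$,
\begin{equation}\label{eq:relations}
\sum_{h\in\Zn}\omega^{-\ell h}\;z^{\,r^{b+h\one_i}(a)}\,P(b+h\one_i)=0\qquad\text{for every }\ell\in J_{i,a}\enspace .
\end{equation}

\subsection{Leading Terms}\label{sec:leading}

Define
\begin{equation}\label{eq:phi}
\Phi_N(\sigma)=\max_{b\in\Zn^V}\,\bigl\{\deg P(b)+r^b(\sigma)\bigr\}\enspace .
\end{equation}
This is finite because $P\neq0$. If $b$ attains the maximum for $\tau$, then $\Phi_N(\tau)-\Phi_N(\sigma)\le r^b(\tau)-r^b(\sigma)$, and $r^b\in B$ by~\eqref{eq:support}. So $\Phi_N$ satisfies (a).

For (b), fix $\sigma\in f_i$, let $a=\sigma_{V_i}$, and let $b$ attain the maximum in~\eqref{eq:phi} for $\sigma$. For $h\in\Zn$ put
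\[
Q_h=z^{\,r^{b+h\one_i}(a)}\,P(b+h\one_i)\enspace .
\]
Adding $h\one_i$ to $b$ does not change the perturbation outside $V_i$. Thus the expression maximized in~\eqref{eq:phi}, evaluated at $b+h\one_i$, equals $\deg Q_h$ plus a term independent of $h$. It follows that $\alpha=\deg Q_0$ is the largest of the degrees $\deg Q_h$, and that $b+h\one_i$ attains the maximum for $\sigma$ whenever $h$ lies in
\[
Y=\{h\in\Zn:\ \deg Q_h=\alpha\}\enspace .
\]

We claim that $|Y|>x_{i,a}N$. For $h\in Y$ let $c_h\neq0$ be the coefficient of $z^\alpha$ in $Q_h$. Taking the coefficient of $z^\alpha$ in~\eqref{eq:relations} gives
\[
\sum_{h\in Y}\omega^{-\ell h}\,c_h=0\qquad\text{for every }\ell\in J_{i,a}\enspace .
\]
Suppose that $|Y|\le|J_{i,a}|$, and keep the equations for $|Y|$ consecutive values of $\ell$. Their matrix is, up to scaling of the columns, a Vandermonde matrix with the distinct nodes $\omega^{-h}$, $h\in Y$. It is invertible, so every $c_h$ vanishes. This is impossible, since $0\in Y$. Therefore $|Y|\ge\lfloor x_{i,a}N\rfloor+1$, which proves the claim.

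Let $h\in Y$ and $b'=b+h\one_i$. For every $v\in V_i$ and $y\in\Omega_v$,
\[
\Phi_N(\sigma^{v\to y})\ \ge\ \deg P(b')+r^{b'}(\sigma^{v\to y})\ =\ \Phi_N(\sigma)+r^{b'}_v(y)-r^{b'}_v(a_v)\enspace .
\]
In other words $r^{b'}\in C_{i,a}(u)$, where $u_{v,y}=\Delta_{v,y}\Phi_N(\sigma)$. By the claim and (S2),
\begin{equation}\label{eq:approx}
F_{i,a}\bigl((\Delta_{v,y}\Phi_N(\sigma))_{v,y}\bigr)\ \ge\ x_{i,a}-N^{-1/3}\enspace .
\end{equation}

It remains to let $N$ grow. Subtract a constant from each $\Phi_N$ so that it vanishes at a fixed state. By (a) and the boundedness of $B$, the functions $\Phi_N$ are uniformly bounded. Since $\Omega$ is finite, a subsequence converges to a function $\Phi$, which satisfies (a). Distribution functions are upper semicontinuous, so~\eqref{eq:approx} gives (b) for $\Phi$. This proves Lemma~\ref{lem:potential}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

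We apply Lemma~\ref{lem:potential} with $x_{i,a}=x_i\,\mu(a)/\mu(f_i)$, where $\mu(a)=\prod_{v\in V_i}\mu_v(a_v)$. Let $\nu_v$ be the law of
\[
r_v(y)=\ln\bigl(\mu_v(y)/\xi_y\bigr)\qquad(y\in\Omega_v)\enspace ,
\]
where the $\xi_y$ are independent exponential random variables of mean $1$.

Fix $y_0\in\Omega_v$ and real numbers $u_y$ with $u_{y_0}=0$. The event that $r_v(y)-r_v(y_0)\le u_y$ for all $y$ says that $y_0$ minimizes $\xi_y/(\mu_v(y)\ee^{-u_y})$. These are independent exponential variables with rates $\mu_v(y)\ee^{-u_y}$. Hence
\begin{equation}\label{eq:gumbel}
\nu_v\{r_v:\ r_v(y)-r_v(y_0)\le u_y\text{ for all }y\}=\frac{\mu_v(y_0)}{\sum_y\mu_v(y)\ee^{-u_y}}\enspace .
\end{equation}

\noindent{\bf The range.}
Let $y_0$ be the value of $v$ in $\sigma_1$, let $p=\mu_v(y_0)$, and let $G_v=\max_yr_v(y)-r_v(y_0)\ge0$. By~\eqref{eq:gumbel}, for $u\ge0$,
\[
\Pr[G_v>u]=\frac{(1-p)\ee^{-u}}{p+(1-p)\ee^{-u}}\le\frac{1-p}{p}\,\ee^{-u}\enspace .
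\]
Therefore
\[
\E\bigl[\ee^{G_v/2}\bigr]=1+\frac12\int_0^\infty\ee^{u/2}\Pr[G_v>u]\,du\le1+\frac{1-p}{p}=\frac1p\enspace .
\]
By independence, $\E[\exp(\frac12\sum_vG_v)]\le1/\mu(\sigma_1)$. Markov's inequality, which is strict for the event that a positive random variable exceeds a threshold, gives
\[
\Pr\Bigl[\sum_vG_v>T_0\Bigr]<\frac{\ee^{-T_0/2}}{\mu(\sigma_1)}=Z(x)\enspace .
\]
Let $B$ be the intersection of $\{r:\sum_vG_v\le T_0\}$ with a ball so large that $\nu(B)>1-Z(x)$, and let $\Phi$ be the function given by Lemma~\ref{lem:potential}. By part (a),
\begin{equation}\label{eq:range}
\Phi(\tau)-\Phi(\sigma_1)\le T_0\qquad\text{for all }\tau\in\Omega\enspace .
\end{equation}

\noindent{\bf The drift.}
Consider a step that addresses $f_i$ at $\sigma$ with distribution $\rho$. Write $a=\sigma_{V_i}$ and $u_{v,y}=\Delta_{v,y}\Phi(\sigma)$, and let $g=\sum_{v,y}\rho(v,y)u_{v,y}$ be the expected change of $\Phi$. By part (b) and~\eqref{eq:gumbel},
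\begin{equation}\label{eq:pseudo}
-\sum_{v\in V_i}\ln\sum_y\mu_v(y)\ee^{-u_{v,y}}\ \ge\ \ln\frac{x_{i,a}}{\mu(a)}\ =\ \ln\frac{x_i}{\mu(f_i)}\enspace .
\end{equation}
For every distribution $\kappa$ on $\Omega_v$, Jensen's inequality gives
\[
\ln\sum_y\mu_v(y)\ee^{-u_{v,y}}\ \ge\ \sum_{y:\,\kappa(y)>0}\kappa(y)\ln\frac{\mu_v(y)\ee^{-u_{v,y}}}{\kappa(y)}\ =\ -\sum_y\kappa(y)u_{v,y}-\KL(\kappa\|\mu_v)\enspace .
\]
Apply this to $\kappa_v^\lambda$ for an admissible $\lambda$. Since $u_{v,\sigma_v}=0$, we have $\sum_{v,y}\kappa_v^\lambda(y)u_{v,y}=\lambda g$. So~\eqref{eq:pseudo} yields
\[
\lambda g\ \ge\ \ln\frac{x_i}{\mu(f_i)}-\sum_{v\in V_i}\KL(\kappa_v^\lambda\|\mu_v)\enspace .
\]
The supremum of the right-hand side over admissible $\lambda$ is at least $\ln(x_i/\gamma_i)>0$. Hence $g>0$, and since $\lambda\le|V_i|$,
\begin{equation}\label{eq:drift}
g\ \ge\ \frac{1}{|V_i|}\ln\frac{x_i}{\gamma_i}\enspace .
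\end{equation}

\noindent{\bf Conclusion.}
Let $M_i(t)$ count the steps among the first $t$ that address $f_i$. By~\eqref{eq:drift}, the expected total change of $\Phi$ during these $t$ steps is at least $\sum_i\E[M_i(t)]\ln(x_i/\gamma_i)/|V_i|$. By~\eqref{eq:range} it is at most $T_0$. Letting $t\to\infty$ proves the theorem. \qed

\section{Application to Satisfiability}\label{sec:sat}

\subsection{Earlier Works and Statement of Result}

In a $k$-CNF formula every clause has $k$ literals on distinct variables. Two clauses conflict when one contains a literal whose negation is in the other. Gebauer, Szab\'o and Tardos~\cite{GST} showed that the LLL is asymptotically tight for such formulas. They constructed unsatisfiable $k$-CNF formulas in which each clause shares variables with at most $(1/\ee+O(k^{-1/2}))2^k$ others, and ones in which each variable occurs at most $(2/\ee+O(k^{-1/2}))2^k/k$ times. The Moser--Tardos algorithm matches both bounds in the leading term. For the second, see~\cite{GST} and the sharper analysis of Harris~\cite{Harris}.

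For WalkSAT, Papadimitriou~\cite{Papa} proved a quadratic bound on satisfiable 2-CNF formulas, and Sch\"oning~\cite{Schoening} gave exponential bounds for general formulas, using restarts. On random formulas WalkSAT runs in linear time at low densities~\cite{AB,CF} and stalls well below the satisfiability threshold~\cite{CHH}. Gao, He and Jiang~\cite{GHJ} recently proved exponential separations between WalkSAT and the Moser--Tardos algorithm on 3-CNF formulas with few occurrences per variable.

We show that WalkSAT matches both bounds of~\cite{GST}.

\begin{theorem}\label{thm:walksat}
Let $k\ge2$, and let $D\ge1$ be a real number with $\ee(D+1)\le2^k$. Consider a $k$-CNF formula on $n$ variables in which either
\begin{enumerate}
\item[(i)] every clause conflicts with at most $D$ others, or
\item[(ii)] every variable occurs in at most $2D/k$ clauses.
\end{enumerate}
Let
\[
\delta=\log_2\frac{2^k}{\ee(D+1)}+\frac{1}{2(D+1)}\enspace .
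\]
For every initial assignment and every rule for selecting violated clauses, WalkSAT finds a satisfying assignment after at most $2kn/\delta$ flips in expectation. For $t\ge4kn/\delta$, the probability that it makes at least $t$ flips is at most $\exp(-\delta^2t/(32k^2))$.
\end{theorem}

Thus WalkSAT succeeds with up to $2^k/\ee-1$ conflicts per clause, or up to $2^{k+1}/(\ee k)-2/k$ occurrences per variable. It always makes at most $4kn(D+1)$ flips in expectation, and it makes $O(kn)$ if $\ee(D+1)$ is below $2^k$ by a constant factor.

Practical solvers mix random flips with greedy ones~\cite{SKC}. In the \emph{walk with noise $\eta$}, each step is a WalkSAT step with probability $\eta$, independently of the past. Otherwise an arbitrary rule, which may depend on the history, flips at most one variable anywhere in the formula. The walk stops at a satisfying assignment.

\begin{theorem}\label{thm:noise}
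Let $1/2<\eta<1$.
\begin{enumerate}
\item[(a)]
Suppose that every clause of a $k$-CNF formula on $n$ variables conflicts with at most $D\ge1$ others, and that
\[
\epsilon:=2-\frac1\eta-\frac{\log_2(\ee(D+1))}{k}>0\enspace .
\]
Then from every initial assignment, every walk with noise $\eta$ stops after at most $n/(\eta\epsilon)$ steps in expectation.
\item[(b)]
Let $2-1/\eta<\alpha<1$ and let $k$ be large enough. For every multiple $n$ of $k$ there is a satisfiable $k$-CNF formula on $n$ variables, with at most $2^{\alpha k}$ conflicts per clause, on which some walk with noise $\eta$ needs $\ee^{\Omega(n)}$ steps in expectation from some initial assignment.
\end{enumerate}
\end{theorem}

Part (b) is proved in Appendix~\ref{sec:lower}.

\subsection{Background}

Call $\Psi:\{0,1\}^V\to\R$ \emph{$L$-Lipschitz} if every flip changes it by at most $L$, and write $\Delta_v\Psi(\sigma)$ for its change when $v$ is flipped in $\sigma$. We use the following standard drift bound.

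\begin{lemma}\label{lem:drift}
Let $\Psi$ be $L$-Lipschitz. Suppose that each step of a walk flips at most one variable and, given the past, increases $\Psi$ by at least $g>0$ in expectation. Then the walk makes at most $Ln/g$ steps in expectation. For $t\ge2Ln/g$, it makes at least $t$ steps with probability at most $\exp(-g^2t/(8L^2))$.
\end{lemma}
\begin{proof}
Any two values of $\Psi$ differ by at most $Ln$, which gives the first claim as in Section~\ref{sec:mainproof}. If a step is ever made then $g\le L$. Extend the sequence of increments of $\Psi$ by the constant $g$ after the walk stops. All increments then lie in $[-L,L]$ and have conditional mean at least $g$. If the walk makes $t$ steps, the first $t$ increments sum to at most $Ln\le gt/2$. By the Azuma--Hoeffding inequality this has probability at most $\exp(-(gt/2)^2/(2L^2t))$.
\end{proof}

For $D\ge1$, let
\[
x_D=\frac{1}{(D+1)(1+1/D)^D}\enspace .
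\]
The inequality $\ln(1+u)\le u(2+u)/(2+2u)$, valid for $u\ge0$, gives $D\ln(1+1/D)\le1-1/(2D+2)$. Hence
\begin{equation}\label{eq:xD}
\log_2x_D\ \ge\ -\log_2(\ee(D+1))+\frac{1}{2(D+1)}\enspace .
\end{equation}
If every clause conflicts with at most $D$ others, then by Lemma~\ref{lem:psi} with $\psi_i=1/D$, the constant vector $x_i=x_D$ satisfies Shearer's condition.

\subsection{Applying our Framework}

\begin{lemma}\label{lem:boolean}
Let the flaws be the clauses of a CNF formula, and let $x$ satisfy Shearer's condition. Then there is a $1$-Lipschitz function $\Phi$ such that, whenever $\sigma$ violates the $i$-th clause,
\[
\sum_{v\in V_i}\Delta_v\Phi(\sigma)\ \ge\ |V_i|+\log_2x_i\enspace .
\]
\end{lemma}
\begin{proof}
Let $\xi$ be the symmetric random variable on $[-1,1]$ with $\Pr[\xi\le u]=2^{u-1}$ for $0\le u\le1$. For $-1\le u\le0$ we have $\Pr[\xi\le u]=1-2^{-u-1}\le2^{u-1}$, because $2^u+2^{-u}\ge2$. So $\Pr[\xi\le u]\le2^{u-1}$ for every real $u$.

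Let $\nu_v$ be the law of $(r_v(0),r_v(1))=(0,\xi)$, and let $B$ be the support of $\nu$. Apply Lemma~\ref{lem:potential}, noting that each clause has one pattern. Part (a) says that $\Phi$ is $1$-Lipschitz. By the symmetry of $\xi$, part (b) gives
\[
x_i\ \le\ \prod_{v\in V_i}\Pr[\xi\le\Delta_v\Phi(\sigma)]\ \le\ \prod_{v\in V_i}2^{\Delta_v\Phi(\sigma)-1}\enspace .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walksat}]
By~\eqref{eq:xD}, $k+\log_2x_D\ge\delta$. By Lemma~\ref{lem:drift} with $L=2$ and $g=\delta/k$, it suffices to find a $2$-Lipschitz function $\Psi$ such that, whenever $\sigma$ violates the $i$-th clause,
\begin{equation}\label{eq:goal}
\sum_{v\in V_i}\Delta_v\Psi(\sigma)\ \ge\ k+\log_2x_D\enspace .
\end{equation}
In case (i), Lemma~\ref{lem:boolean} with $x_i=x_D$ provides it.

In case (ii) we add a linear term, which plays the role of the biased measure in~\cite{GST}. Let $d(\ell)$ be the number of clauses containing the literal $\ell$, and let $c=\log_2(1+1/D)$. The $i$-th clause $C_i$ conflicts with at most $D_i=\sum_{\ell\in C_i}d(\bar\ell)$ others. By Lemma~\ref{lem:psi} with $\psi_i=1/D$, the numbers $x_i=2^{-cD_i}/(D+1)$ satisfy Shearer's condition. Let $\Phi$ be given by Lemma~\ref{lem:boolean}, and let
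\[
\Psi(\sigma)=\Phi(\sigma)+\frac c2\sum_{\ell\text{ true in }\sigma}d(\bar\ell)\enspace .
\]
Making a false literal $\ell$ true changes the second term by $\frac c2(d(\bar\ell)-d(\ell))$. In absolute value this is at most $cD/k\le(\log_2\ee)/k<1$, so $\Psi$ is $2$-Lipschitz. If $\sigma$ violates $C_i$, then all literals of $C_i$ are false, and
\begin{align*}
\sum_{v\in V_i}\Delta_v\Psi(\sigma)
&\ge k-\log_2(D+1)-cD_i+\frac c2\sum_{\ell\in C_i}\bigl(d(\bar\ell)-d(\ell)\bigr)\\
&=k-\log_2(D+1)-\frac c2\sum_{\ell\in C_i}\bigl(d(\ell)+d(\bar\ell)\bigr)\\
&\ge k-\log_2(D+1)-cD\enspace .
\end{align*}
The last expression equals $k+\log_2x_D$, which proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}(a)]
Take $\Phi$ from Lemma~\ref{lem:boolean} with $x_i=x_D$. By~\eqref{eq:xD}, a WalkSAT step increases $\Phi$ in expectation by at least
\[
1-\frac{\log_2(\ee(D+1))}{k}=\epsilon+\frac1\eta-1\enspace .
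\]
Any other step decreases $\Phi$ by at most $1$. The expected increase per step is therefore at least $\eta(\epsilon+1/\eta-1)-(1-\eta)=\eta\epsilon$, and Lemma~\ref{lem:drift} applies with $L=1$.
\end{proof}

\newpage
\appendix

\section{A Matching Lower Bound for Walks with Noise}\label{sec:lower}

We prove Theorem~\ref{thm:noise}(b). Since $\alpha>2-1/\eta$, we can choose $\beta$ with $1-\alpha<\beta<(1-\eta)/\eta$. Note that $0<\beta<1$. Choose $0<\theta<\min\{\beta,1/2\}$ so small that $1-\beta+H(\theta)<\alpha$.

Divide the variables into $n/k$ blocks of size $k$, and mark $\lfloor\beta k\rfloor$ variables in each block. For every assignment to a block in which at most $\theta k$ marked variables equal $1$, include the clause that forbids it. For large $k$, the number of clauses in a block is at most
\[
2^{k-\lfloor\beta k\rfloor}\,2^{H(\theta)k}\le2^{\alpha k}\enspace ,
\]
and clauses in different blocks do not conflict. Also $\lfloor\beta k\rfloor>\theta k$ for large $k$, so the all-ones assignment satisfies the formula.

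Let $W$ be the total number of marked variables equal to $1$. Every satisfying assignment has $W>\theta n$. Start from the all-zeros assignment, and let the arbitrary rule flip a marked variable from $1$ to $0$ if there is one, and do nothing otherwise.

In each step $W$ changes by at most $1$. It increases with probability at most $p=\eta\beta$, and if $W>0$ it decreases with probability at least $q=1-\eta>p$. Let $R=q/p>1$. When $W>0$, the expected change of $R^W$ is at most
\[
R^W\bigl(p(R-1)-q(1-1/R)\bigr)=0\enspace .
\]
When $W=0$, it is at most $p(R-1)\le1$. If the number of steps $M$ has finite expectation, then optional stopping for the bounded process $R^W$ gives $R^{\theta n}\le1+\E[M]$. In either case $\E[M]\ge R^{\theta n}-1$. \qed

\end{document}
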